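\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand\hy{\mathbf H}
\newcommand\re{\mathbf R}
\newcommand\cx{\mathbf C}
\newcommand\z{\mathbf Z}
\newcommand\bd{\partial}
\DeclareMathOperator{\Isom}{Isom}

\begin{document}

\title{Every closed orientable 5-manifold is a quotient of hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every closed orientable 3-manifold is the underlying space of a hyperbolic orbifold, and Gromov has asked whether this remains true in higher dimensions. We show that it is true in dimension 5. There is one cocompact lattice $\Gamma$ in $\Isom\hy^5$ such that every closed connected orientable smooth 5-manifold is PL homeomorphic to $\hy^5/G$ for a finite-index subgroup $G$ of $\Gamma$. The lattice is built from Makarov's prism and the right-angled 120-cell. The subgroups come from branched covers of the 5-sphere that are constructed by immersion theory.
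\end{abstract}

\maketitle

\section{Introduction}

Suppose that $G$ is a cocompact discrete group of orientation-preserving isometries of hyperbolic space $\hy^n$, possibly with torsion. The quotient $N=\hy^n/G$ may still be a PL manifold. It then has a hyperbolic metric on the complement of a codimension-2 polyhedron, with cone angles of the form $2\pi/k$. We say that $N$ is the \emph{underlying space} of a hyperbolic orbifold. A hyperbolic link complement in $N$ is the limiting case in which the cone angle is zero.

When $n=3$, every closed orientable manifold carries structures of both kinds. It contains a hyperbolic link \cite{Myers}, and it is a quotient of $\hy^3$ by a finite-index subgroup of one fixed lattice, by a theorem of Hilden, Lozano, Montesinos and Whitten \cite{HLMW}. Ivan\v si\'c \cite{Iv} and Ivan\v si\'c, Ratcliffe and Tschantz \cite{IRT} took the first kind of structure to dimension 4, where they found twelve hyperbolic links in the sphere. As they point out, such a link complement has the same Euler characteristic as the ambient manifold. This rules out many 4-manifolds. If hyperbolic geometry is to describe all manifolds of some dimension above 3, the natural candidate is the second kind of structure.

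Gromov \cite{Gromov} asked whether every closed smooth manifold is PL homeomorphic to the underlying space of a hyperbolic orbifold. Panov and Petrunin \cite[\S2]{PP} asked further whether one lattice suffices in each dimension. They showed that in dimensions 3 and 4 one lattice produces quotients with all finitely presented fundamental groups, although these quotients need not be manifolds. Their survey \cite{PP2} lists Gromov's question as open for every $n\ge4$. More recently, Stover \cite{Stover} realized $\cx P^2$, and Lin and Martelli \cite{LM} realized infinitely many symplectic 4-manifolds. In dimension 5 the evident examples are $S^5$, obtained by doubling a compact Coxeter polytope, and its orbifold covers.

In this paper we answer both questions for orientable 5-manifolds. We construct a cocompact lattice $\Gamma<\Isom\hy^5$ such that \emph{every closed connected orientable smooth 5-manifold is PL homeomorphic to $\hy^5/G$ for a finite-index subgroup $G$ of $\Gamma$} (Theorem~\ref{main}).

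The constructions of \cite{HLMW} and \cite{PP} use compact right-angled polytopes, and $\hy^5$ has none \cite{Vinberg}. In \S\ref{lattice} we find a substitute whose angles are $\pi/2$ and $\pi/4$. In \S\ref{blocks} we show that it allows a convex cocompact orbifold to be doubled along any region of its boundary. In \S\ref{sphere} we use doubling to make orbifold structures on $S^5$ with very large singular sets. Finally, in \S\ref{covers} we present an arbitrary manifold as a branched cover of $S^5$ whose branch set fits inside one of these singular sets. We first map the complement of a ball by immersion theory. We then move the boundary sphere into standard position, adding a sheet to the cover whenever the sphere has to move backward.

Several ingredients go back to earlier work. Convex hulls in reflection tilings come from Scott \cite{Scott} and Agol, Long and Reid \cite{ALR}. Doubling along walls with even angles is used by Allcock \cite{Allcock}, and reflecting in small spheres that follow a prescribed set is used in \cite{GLT,Kapovich}. The last step of \S\ref{covers} is in the spirit of the wrinkling method \cite{EMw}. No computer calculation is involved.

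\section{Some preliminary facts}
\label{prelims}

We use regular neighborhoods and collars as in \cite{RS}. A PL 5-manifold has a unique smoothing, and we pass between the two categories as convenient. Quotients by discrete groups get their PL structure from equivariant smooth triangulations. An equivariant piecewise smooth homeomorphism may then be replaced by a PL one \cite{Illman}.

A \emph{region} in a manifold is a closed codimension-0 subpolyhedron with bicollared frontier. It is \emph{transverse} to a family of subpolyhedra if they are all products in some bicollar. Moving the frontier to a generic level of that bicollar is an isotopy that preserves the family. It also makes the region transverse to any further finite family.

Let $L$ be a triangulation with barycentric coordinates $x_v$, and choose weights $a_v>0$. The \emph{dual cell} of a vertex $v$ is the set where $a_vx_v\ge a_ux_u$ for all $u$. The \emph{dual skeleton} is the set of points that lie in more than one dual cell. Dual cells are transverse to subcomplexes. Dual cells defined by different generic systems of weights are transverse to each other, since in the coordinates $\log x_v$ they are generic translates of one fan.

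\begin{proposition}
\label{push}
Let $Y$ be a proper locally flat hypersurface that is a full subcomplex of a triangulated manifold. Then $Y$ is isotopic, inside the union of the dual cells of its vertices, to a hypersurface in the dual skeleton.
\end{proposition}

\begin{proof}
This union is an interval bundle over $Y$, and the dual cell of $v$ is the part over the dual cell of $v$ in $Y$. Choose one end of the bundle over each cell. Where the choices over two adjacent cells disagree, add the part of the bundle over their intersection. The result is the graph of a step function, and is isotopic to the zero section.
\end{proof}

A \emph{rotation} is an isometry whose fixed set has codimension 2. The \emph{singular set} of $\hy^5/G$ is the image of the fixed sets of the rotations in $G$.

\begin{proposition}
\label{lift}
Let $G<\Isom^+\hy^5$ be a cocompact lattice whose rotations have even order, with $\hy^5/G\cong S^5$. Let $N\to S^5$ be a PL branched cover, where $N$ is a closed connected manifold. Suppose that the branching indices are at most 2 and that the branch set lies in the singular set. Then $N\cong\hy^5/G'$ for a finite-index subgroup $G'$ of $G$.
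\end{proposition}

\begin{proof}
Let $U$ be the image of the set of points with trivial stabilizer. The kernel of $\pi_1U\to G$ is normally generated by the elements $\mu^k$, where $\mu$ is a meridian of a 3-dimensional singular stratum and $k$ is its order. The monodromy of $\mu$ has order 1 or 2, so the monodromy factors through $G$. Let $G'$ be the stabilizer of a sheet. Then $\hy^5/G'$ and $N$ are completions of the same covering of $U$, and so are PL homeomorphic \cite{Fox}.
\end{proof}

A triangulated $n$-ball is an \emph{iterated double} if it is a simplex, or if it is obtained by gluing two copies of an iterated double $K$ along an $(n-1)$-ball in $\bd K$ that is a full subcomplex of $K$. An iterated double has a simplicial folding map onto a simplex.

\begin{proposition}
\label{cofinal}
Every triangulation of a simplex $\Delta^n$ has a subdivision that is an iterated double.
\end{proposition}

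\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. Identify $\bd\Delta^n$ with the double of $\Delta^{n-1}$. By induction, $\Delta^{n-1}$ has an iterated double $K'$ as a subdivision, such that $\bd K'$ is full and the double of $K'$ subdivides the barycentric subdivision of $\bd\Delta^n$. The cone on $K'$ is an iterated double. Doubling it along the cone on $\bd K'$ gives an iterated double $\tau$ that subdivides the barycentric subdivision of $\Delta^n$.

Now let $K$ be an iterated double subdividing $\Delta^n$. Use the folding map to replace each simplex of $K$ with a copy of $\tau$. The result is again an iterated double: perform the doublings of $\tau$ and then those of $K$. It can be realized as a subdivision of any derived subdivision of $K$. Given a hyperplane, choose the centers of the derived subdivision on the hyperplane whenever possible, so that the hyperplane section becomes a subcomplex. Do this in turn for all hyperplanes spanned by simplices of the given triangulation.
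\end{proof}

We also need the following form of immersion theory \cite{Hirsch,EM}.

\begin{theorem}
\label{hirsch}
Consider a bundle monomorphism $TM\to TM'$ that is the differential of an immersion near a closed subpolyhedron $A\subset M$. Suppose that $\dim M<\dim M'$, or that the dimensions are equal and no component of $M-A$ has compact closure. Then the monomorphism is homotopic, relative to a neighborhood of $A$, to the differential of an immersion. If $\dim M<\dim M'$, two immersions whose differentials are homotopic through monomorphisms are regularly homotopic.\qed
\end{theorem}

\section{The 120-cell, a slab and the lattice}
\label{lattice}

Let $\phi$ be the golden ratio. Write $\re^{4,1}$ as the orthogonal sum of the quaternions and a line spanned by $e$, where $\langle e,e\rangle=-\phi$. The binary icosahedral group $2I$ consists of the 24 Hurwitz units and the even permutations of $\frac12(\pm\phi,\pm1,\pm\phi^{-1},0)$. Neighboring elements have inner product $\phi/2$. For $q\in2I$ define unit vectors
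$$r_q=\phi q+e,\qquad s_q=\phi\big((1+i)q+e\big).$$
Neighboring vectors $r_q$ have inner product $1/2$, and neighboring vectors $s_q$ are orthogonal. Thus the $r_q$ are the normals of a regular 120-cell in $\hy^4$ with dihedral angle $2\pi/3$, and the $s_q$ are the normals of a right-angled 120-cell $Z$. The first of these polytopes tiles $\hy^4$. The symmetry group of its tiling is $\Gamma_4=[5,3,3,3]$, which contains the reflections in all $q$ and $r_q$.

Put $p=\frac12(\phi+i+\phi^{-1}j)$ and $p'=\frac12(-1+\phi^{-1}i-\phi j)$. Both lie in $2I$, and
$$s_q=p'q+\phi\,r_{pq},\qquad \langle p'q,r_{pq}\rangle=-\phi/2.$$
So $s_q$ is the image of $p'q$ under the reflection in $r_{pq}$. Therefore the reflection group $R_2$ of $Z$ is contained in $\Gamma_4$.

Let $V_4<\Gamma_4$ be the Klein group of conjugations by $1,i,j,k$. It preserves $Z$. The real part of $(1+i)q$ is largest for the four elements $q=\frac12(\phi-i\pm\phi^{-1}j)$ and $q=\frac12(1-\phi i\pm\phi^{-1}k)$. Hence the ray in the direction of $1$ leaves $Z$ at a vertex $o$. For these $q$, all three imaginary coordinates of $(1+i)q$ are nonzero. So $V_4$ permutes the four sides at $o$ simply transitively.

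Makarov \cite{Makarov,Vinberg} found a compact Coxeter prism in $\hy^5$ whose base is the simplex of $\Gamma_4$. The base is perpendicular to the five lateral sides. The top makes an angle $\pi/4$ with the lateral side corresponding to $r_q$, and is perpendicular to the other four. Take the union of its translates under $\Gamma_4$ and the reflection in $\hy^4$. This is a convex right-angled polyhedron $\Pi$, the \emph{slab}. It lies within bounded distance of $\hy^4$, and its sides are compact. Let $R_1$ be its reflection group, and define
$$\Gamma=R_1\rtimes(R_2\rtimes V_4).$$

The group $\Gamma$ is a cocompact lattice, because $R_1\rtimes R_2$ is the reflection group of the part of $\Pi$ over $Z$. The sides of $Z$ extend to mirrors of $\Pi$, so this polytope has angles $\pi/2$ and $\pi/4$. Since $V_4$ preserves orientation, every reflection of $\Gamma$ lies in $R_1\rtimes R_2$. We call the mirrors of these reflections \emph{walls}. Finite subgroups of $\Gamma$ are 2-groups, so every rotation in $\Gamma$ has even order.

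\begin{proposition}
\label{hull}
There is a constant $\kappa$ with the following property. For every closed convex set $C\subset\hy^5$ there is a convex polyhedron $P$ that contains $C$ and lies in its $\kappa$-neighborhood. It is bounded by walls, has dihedral angles $\pi/2$ and $\pi/4$, and is invariant under the stabilizer of $C$ in $\Gamma$.
\end{proposition}

\begin{proof}
We use Scott's observation \cite{Scott,ALR}: in a tiling by copies of a compact right-angled polytope, a point far enough from a convex set is separated from it by a wall.

Let $U$ be the intersection of the half-spaces that contain $C$ and are bounded by walls of $R_1$. It is a right-angled union of slabs. Let $F$ be a side shared by two of these slabs. Its wall meets $C$, so the projection of $C$ to this wall is a convex set within bounded distance of $C$. The wall is tiled by compact right-angled sides of slabs. If a point of $F$ were far from the projection, a perpendicular wall of $R_1$ would separate it from $C$, which is impossible. So all shared sides lie within some uniform distance $\kappa_1$ of $C$.

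In each slab of $U$, take the points within distance $\kappa_1+1$ of $C$ and project them to the central hyperplane. Form the hull of this convex set in the tiling of that hyperplane by copies of $Z$, and keep only the part of the slab over the hull. Let $P$ be the union of the truncated slabs.

Near a shared side, $P$ agrees with $U$. Elsewhere it agrees locally with one truncated slab. Hence $P$ is convex and has the stated angles. It contains $C$, and by Scott's observation it lies within a uniform distance of $C$. The construction involves no choices, so $P$ is invariant.
\end{proof}

\section{Blocks and their doubles}
\label{blocks}

Let $G<\Gamma$ be convex cocompact, with nonempty domain of discontinuity $\Omega$. We call $X=(\hy^5\cup\Omega)/G$ a \emph{block}. Its \emph{free boundary} is $\Omega/G$. Its \emph{mirror} is the image of the fixed sets of the reflections in $G$, and its singular set is defined as before.

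Suppose $P$ is a $G$-invariant convex polyhedron with $P/G$ compact. The flow of an invariant outward vector field then identifies $P/G$ with $X$, preserving the mirror and the singular set. All blocks that we use are PL balls.

\begin{proposition}
\label{carve}
Let $D$ be a region in the free boundary of a block $X$, transverse to the strata of the orbifold. Then $X$ has a new structure, as a block or a compact quotient of $\hy^5$ by a subgroup of $\Gamma$, whose mirror is the union of the old mirror and $D$. The new singular set contains the old one, as well as the intersection of $D$ with the old mirror.
\end{proposition}

\begin{proof}
Apply the product structure theorem of smoothing theory to one stratum after another (see \cite{LR}). We may then assume that $D$ lifts to $\{f\ge0\}$, where $f$ is a smooth $G$-invariant function on $\Omega$ having $0$ as a regular value.

Let $C_0$ be the convex hull of the limit set, or a fixed point if $G$ is finite. Apply Proposition~\ref{hull} to the neighborhood of $C_0$ of radius $\log(1/\varepsilon)$. This gives a $G$-invariant polyhedron $P$ with sides $P_i$.

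We work in finitely many upper half-space charts that cover a fundamental set in $\Omega$. The distance from $C_0$ is $\log(1/\text{height})+O(1)$. Therefore $\bd P$ lies at heights comparable to $\varepsilon$, and $P_i$ lies on a hemisphere whose radius is comparable to $\varepsilon$. Let $a_i$ be the center of this hemisphere. Fix an invariant outward vector field that is normal to $\Omega$ along $\Omega$. For small $\varepsilon$ it is transverse to the sides of $P$. Its flow gives a homeomorphism $\pi\colon\bd P\to\Omega$ that is within $O(\varepsilon)$ of vertical projection in the $C^1$ norm.

Call $P_i$ \emph{positive} if the mean of $f$ over the ball bounded by its wall is nonnegative, using an invariant volume on $\Omega$. Call it \emph{negative} otherwise. This mean equals $f(a_i)+O(\varepsilon^2)$. Let $D'$ be the image under $\pi$ of the positive sides. We claim that $D'$ is equivariantly isotopic to $\{f\ge0\}$ for small $\varepsilon$.

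Let $x$ be a frontier point of $D'$, so that $f(x)=O(\varepsilon)$. Consider the sides through $\pi^{-1}x$, and let $\sigma_i=\pm1$ be their signs. Their normals are linearly independent, and only finitely many Gram matrices can occur. Hence there is a vector $w$ of bounded length with
$$w\cdot(a_j-a_i)=\varepsilon(\sigma_j-\sigma_i)$$
for all these sides. Put $\xi=\nabla f(x)+\delta w$, where $\delta>0$ is independent of $\varepsilon$ and so small that $df(\xi)>0$. If $P_i$ is negative and $P_j$ is positive, then
$$\xi\cdot(a_j-a_i)\ge2\delta\varepsilon-O(\varepsilon^2).$$
The vertical projection of $P_i\cap P_j$ is perpendicular to $a_j-a_i$, and that of $P_j$ lies on the side toward which this vector points. Thus, for small $\varepsilon$, the vector $\xi$ is transverse to every face of the frontier at $x$ and points into $D'$.

These conditions on $\xi$ are open and convex. A partition of unity gives an invariant vector field on a fixed neighborhood of $\{f=0\}$ along which $f$ increases, and which crosses the frontier of $D'$ only inward. Each flow line meets the frontier exactly once. Sliding along the flow lines proves the claim.

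Let $R$ be generated by the reflections in the positive sides. Since $P$ is a Coxeter polyhedron, $RP$ is convex and has $P$ as a fundamental domain for $R$. The group $R\rtimes G<\Gamma$ acts cocompactly on $RP$, with quotient $P/G$. This is the required structure. A point lying on two distinct mirrors is fixed by a rotation, which gives the last assertion.
\end{proof}

In applications we keep track of only part of the singular set. It suffices that $D$ be transverse to that part and to the mirror, by the remark on regions in \S\ref{prelims}. We may also apply Proposition~\ref{carve} in turn to the dual cells of a triangulated region. The region then becomes part of the mirror, and its dual skeleton becomes singular.

\begin{proposition}
\label{operations}
The following operations on blocks produce blocks, or compact quotients of $\hy^5$ by subgroups of $\Gamma$:
\begin{enumerate}
\item doubling along a region $D$ as in Proposition~\ref{carve};
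\item doubling along the whole mirror;
\item boundary connected sum at regular points of the free boundaries.
\end{enumerate}
In each case the new singular set contains the copies of the old singular sets.
\end{proposition}

\begin{proof}
For (1), take the kernel of the map $R\rtimes G\to\z_2$ given by the determinant on $R$. For (2), take the orientation-preserving subgroup. For (3), note that the translates of any wall bound arbitrarily small balls near every point at infinity. Conjugate the two groups in $\Gamma$ so that their chosen small balls are complementary, and apply Klein's combination theorem.
\end{proof}

\section{Orbifold structures on the 5-sphere}
\label{sphere}

Fix $c=1/10$. For a vertex $v$ of a triangulated 5-manifold, let $B_v=\{x_v\ge c\}$. The hypersurface $\{x_v=c\}$ is the \emph{shell} of $v$.

\begin{proposition}
\label{shells}
Let $K$ be a 5-dimensional iterated double, and let $L_0$ be a subdivision in which the shells of $K$ are subcomplexes. Then there is a block without mirror, PL homeomorphic to $|K|$, whose singular set contains a dual skeleton of every shell. These skeletons are formed from a subdivision of $L_0$, with generic weights.
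\end{proposition}

\begin{proof}
It suffices to treat a simplex $\Delta$. In general we fold $K$ onto $\Delta$ and triangulate $\Delta$ finely enough. We then carry out the doublings that define $K$ by Proposition~\ref{operations}(1). The doubling regions are subcomplexes, so they are transverse to the dual skeletons.

Consider
$$T_0=\Big\{y\in\re^6:\ \sum|y_i|=1,\ \max y_i\ge c\Big\}.$$
This is the complement, in the boundary of the cross-polytope, of a regular neighborhood of the face $y\le0$. Together with its hypersurfaces $y_i=0$, it is PL homeomorphic to $\Delta$ together with its shells.

The map $y\mapsto(|y_i|)$ folds the cross-polytope onto a simplex $\Delta'$. For each nonempty set $J$ of indices, let $\Delta_J$ be the copy of $\Delta'$ whose positive coordinates are those in $J$. For $i\notin J$, the copies $\Delta_J$ and $\Delta_{J\cup\{i\}}$ meet in $T_0$ along the set
$$E_{J,i}=\{y\in\Delta':\ y_i=0,\ \max_{j\in J}y_j\ge c\}.$$
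Triangulate $\Delta'$ so that these sets are full subcomplexes and the pulled-back triangulation subdivides $L_0$. Choose generic weights separately on each side of $\Delta'$.

Identify $\Delta'$ with the block of the trivial group, and apply Proposition~\ref{carve} to all the dual cells of all its sides. This makes $\Delta'$ into a compact Coxeter polytope. Take one copy for each $J$, and glue $\Delta_J$ to $\Delta_{J\cup\{i\}}$ along the dual cells of the vertices of $E_{J,i}$. Call the result $T$.

If a dual cell in the $i$th side meets the $k$th side, its vertex has $y_k=0$. Whether this cell is glued therefore does not depend on whether $k\in J$. All dihedral angles are $\pi/2$ or $\pi/4$, so sending the reflections in the $i$th side to the $i$th generator defines a homomorphism to $\z_2^6$. It follows that near any point, $T$ is obtained as follows: reflect the polytope in the glued faces through that point, and divide by the kernel of this homomorphism.

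Thus $T$ is an orientable hyperbolic orbifold with locally convex boundary. It is tiled by copies of the polytope, so it is a block. Reflections in adjacent dual cells of one side have the same image in $\z_2^6$. Hence the intersection of two such glued cells is singular.

Finally, $T$ is $T_0$ with an outer collar attached, cut open along the outer parts of the continuations of the shells. The dual skeletons are products in those continuations. Absorbing the collar finishes the proof.
\end{proof}

The next block is needed for manifolds with nontrivial characteristic classes. Let $A$ be a square. Let $H\subset A$ be a tree with two trivalent vertices and one leaf on each side of $A$. For $r>0$ put
$$B=[0,1]\times[r/2,2r],\qquad Y=\big(\{0\}\times[r,2r]\big)\cup\big([0,1]\times\{r\}\big).$$

\begin{proposition}
\label{gadget}
There is a block $I\times A\times B$, where $I$ is an interval, whose mirror is $I\times A\times\{0\}\times[r/2,2r]$ and whose singular set contains $I\times H\times Y$.
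\end{proposition}

\begin{proof}
The vertex $o$ is fixed by the group $\z_2^4\rtimes V_4<\Gamma$. It acts on $\re^4\times\re$ by signed permutations of the first four coordinates. Its orientation-preserving subgroup $E$ is the kernel of the map $W(D_4)\to S_3$. This map sends the three outer simple reflections to one transposition and the central one to another.

Write the Weyl chamber as $\{y_1,y_2,y_3\ge0\}\times\{y_0\ge0\}$, and identify the octant with $\re^2\times[0,\infty)$ by
$$y\mapsto\big(y\bmod(1,1,1),\ \min y_i\big).$$
The quotient $\re^4/E$ consists of six chambers glued according to $S_3$. It is therefore the product of $\re^2$ with a plane made of six quadrants. The faces $y_i=y_j=0$, for $1\le i<j\le3$, are singular. Together they form the product of two tripods, one in each plane.

The sign change of the last coordinate is the diagram automorphism exchanging $y_2$ and $y_3$. It acts on $\re^4/E$ by reflecting the first plane in one leg of its tripod. Hence the block of $\z_2^4\rtimes V_4$ is $I\times A\times B$ with the stated mirror, but with a tripod in place of $H$. Now double along $I\times a\times B$, where $a\subset\bd A$ is an arc containing exactly one leaf.
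\end{proof}

Regard $S^5$ as the set of triples $(u,z,w)\in\cx^3$ up to positive scaling. Define
$$O=\{z=w=0\},\qquad \Sigma=\{z=w\},\qquad W=\{|z|=|w|\}.$$
Then $S^5$ is the join of the circle $O$ with $S^3$, and $W$ is the join of $O$ with the Clifford torus. We use the join PL structure. Let $\rho$ be the join coordinate, with $\rho=0$ on $O$.

Let $V$ be a closed locally flat 3-manifold in a 5-manifold $M$ that is immersed in $S^5$. We call $V$ \emph{$r$-standard} if two conditions hold. First, $V$ maps into $W$, and is locally flat in $W$ away from $O$. Second, each component of the preimage of $\{\rho\le4r\}$ that meets $V$ is a finite covering of this tube, in which $V$ is the preimage of $\Sigma$.

\begin{proposition}
\label{base}
Given a small $r>0$, every triangulation of $S^5$ has a subdivision $K$ with the following property. Let $V\subset M$ be $r$-standard. Let $Y_1,\dots,Y_m$ be closed locally flat hypersurfaces in shells of vertices of $K$ whose stars lie in $\{\rho>3r\}$. Then there is an orientation-preserving $G<\Gamma$ with $\hy^5/G\cong S^5$ such that
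\begin{enumerate}
\item each $Y_j$ is moved into the singular set by an arbitrarily small isotopy;
\item $V$ is ambient isotopic in $M$ to a submanifold that maps into the singular set.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $X$ be the part of $S^5$ where $u$, $z$ and $w$ lie in the first quadrant. The hypersurface $W$ cuts $X$ into two halves, $X_1=\{|z|\ge|w|\}$ and $X_2$. Each half is the join of the arc $I=O\cap X$ with a cube $A\times[0,1]$. Here $A\times\{0\}$ is a square on the Clifford torus, with coordinates $\arg z$ and $\arg w$.

In $X_1$, choose the cube structure so that $\operatorname{Re}w=0$ consists of one lateral face together with the top. The other three lateral faces are $\operatorname{Im}w=0$, $\operatorname{Re}z=0$ and $\operatorname{Im}z=0$. In $X_2$, exchange the roles of $z$ and $w$.

The six coordinate reflections, followed by the identification of the two cubes, fold $S^5$ onto $X_1$. By Proposition~\ref{cofinal}, the ball $X_1$ has an iterated double as a triangulation, whose pullback $K$ subdivides the given triangulation. We arrange that the faces just named and $W\cap X_1$ are full subcomplexes.

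Now let $V$ and the $Y_j$ be given. Choose a fine subdivision of $X_1$ in which their folded images are subcomplexes, and subdivide it barycentrically. Proposition~\ref{shells} gives a block structure on $X_1$. From its singular set we retain only the dual skeletons of those shells whose stars lie in $\{\rho>3r\}$.

The part $r/2\le\rho\le2r$ of $X_1$ is $I\times A\times B$. The rest of $X_1$ consists of two balls, attached along the faces $\rho=r/2$ and $\rho=2r$. So Proposition~\ref{gadget} gives a second block structure on $X_1$, with mirror $W\cap\{r/2\le\rho\le2r\}$. From its singular set we retain $I\times H\times Y$.

Form the boundary connected sum of the two blocks. By the disc theorem, we may take the half-ball removed from the first to be $\{\rho\le3r\}$, and the one removed from the second to be $\{\rho\ge3r\}$. Orientations can be matched by reflecting $I$. We obtain one block structure on $X_1$ that has both retained sets in its singular set.

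Next apply Proposition~\ref{carve} to $W\cap\{\rho\le r/2\}$. Apply it also to the dual cells of a fine derived triangulation of $W\cap\{\rho\ge2r\}$, in which the folded image of $V$ and the traces of the retained sets are subcomplexes. The mirror is now all of $W\cap X_1$. The dual skeleton is singular, and so is $W\cap\{\rho=2r\}$.

Double along the mirror and identify the result with $X$. Then double successively along the six coordinate faces. This produces $\hy^5/G\cong S^5$, whose singular set contains the preimages of all these sets under the folding. Assertion (1) follows from Proposition~\ref{push}.

For (2), consider the graph on the Clifford torus formed by the copies of $H$. It contains a closed curve $\gamma_1$ that runs once in the direction of $\arg w$ through four copies of $A$. It also contains a similar curve $\gamma_2$ in the direction of $\arg z$. These curves share exactly one arc, the middle edge of one copy of $H$. Removing that arc from their union leaves a simple closed curve $\gamma$. For a suitable choice of the shared copy, $\gamma$ is isotopic in the torus to the circle $z=w$.

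The sets $\gamma_1\times[0,1]$ and $\gamma_2\times[0,1]$ are meridian discs of the two solid tori. Their union is a disc in $S^3$ bounded by $\gamma$. Place this disc at radius $r$ and attach the annulus $\gamma\times[r,2r]$. The result is a disc in the 4-ball of radius $2r$ that is isotopic to the cone on $\gamma$. Its product with $O$ lies in the singular set. So an isotopy supported over $\{\rho\le4r\}$ moves the part of $V$ over $\{\rho\le2r\}$ into the singular set, keeping the rest of $V$ in $W$.

We make this isotopy before choosing the triangulation of $W$. Then Proposition~\ref{push}, applied in $M$, moves the rest of $V$ into the dual skeleton of $W$. Choose the same side at all boundary vertices of each boundary torus. The boundary then moves to a parallel copy, and we join the two copies by a strip in the singular set $W\cap\{\rho=2r\}$.
\end{proof}

\section{Five-manifolds as quotients of hyperbolic space}
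\label{covers}

Let $N$ be a closed connected oriented smooth 5-manifold, and let $V\subset N$ be a closed 3-dimensional submanifold, not necessarily orientable. Its normal bundle $\nu$ has a square $\eta$, associated to $\nu$ by $O(2)\to O(2)/\pm1$. Fiberwise squaring $\nu\to\eta$ is a double cover branched along $V$.

Define a bundle $T^V$ over $N$ as follows. It equals $TN$ away from $V$. Near $V$ it is the pullback of the tangent bundle of the total space of $\eta$. The two are glued by the differential of the squaring map. A map that factors near $V$ as squaring followed by an immersion, and is an immersion elsewhere, has a differential defined on $T^V$.

\begin{proposition}
\label{trivial}
We can choose $V$ so that $T^V$ is trivial over the complement of a point.
\end{proposition}

\begin{proof}
The virtual bundle $T^V-TN$ is pulled back from a universal bundle $\xi$ on the Thom space $MO(2)$. On $MSO(2)=\cx P^\infty$ this bundle becomes $L^2-L$, where $L$ is the universal line bundle. So $w_2(\xi)$ is the Thom class. Also, after inverting 2, the class $p_1(\xi)$ is three times the product of the Thom class and the twisted Euler class.

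By Thom \cite{Thom}, in dimension 5 there is a submanifold $V$ dual to $w_2(N)$. Then $T^V$ is spin, and has a class $q=\frac12p_1\in H^4(N;\z)$. Wu's formula gives $p_1(N)x=P^1x=0$ for all $x\in H^1(N;\z_3)$. So $p_1(N)$ vanishes mod 3, and therefore $q$ is divisible by 3.

A standard $\re P^2\subset\re^4$ has normal Euler number $\pm2$, and both signs occur. Add to $V$ a component $S^1\times\re P^2$ inside a tubular neighborhood of a circle in $N-V$. This keeps $T^V$ spin and changes $q$ by $\pm3$ times the class dual to the circle. We can therefore arrange that $q=0$. A spin bundle of rank 5 with $q=0$ is trivial over any 4-dimensional complex.
\end{proof}

\begin{proposition}
\label{immerse}
There are a ball $D\subset N-V$ and a map $f\colon N-\operatorname{int}D\to S^5$ with the following properties.
\begin{enumerate}
\item Away from $V$, the map $f$ is an orientation-preserving immersion.
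\item Near $V$, it is the squaring map followed by an immersion of a neighborhood $M$ of $V$ in $\eta$. The submanifold $V\subset M$ is $r$-standard for all small $r$.
\item The sphere $f|\bd D$ misses $O$, and is regularly homotopic in $S^5-O$ to a small round sphere.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a point $\infty\notin W$ and a framing of $S^5-\{\infty\}$. Fix also an oriented trivialization of $T^V$ off a point of $N-V$. Any map to $S^5-\{\infty\}$ is then covered by a bundle isomorphism defined on $T^V$. We deform this isomorphism into a differential in several steps.

Choose a section of $\nu$ that vanishes transversely along a link in $V$. Near a component of the link, both $V$ and $\nu$ are modeled on the mapping torus of the identity or of complex conjugation on $\cx$. We may take the section to be $x\mapsto x$ there. Its square is a section of $\eta$, which we perturb near the link from $x^2$ to $x^2+\epsilon$. Call the result $\sigma$. Its zero set $Q$ bounds the bands $\{x\in i\re:|x|^2\le\epsilon\}$, and these are two-sided in $V$.

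Near each component of $Q$, choose new coordinates $(\theta,x)\in S^1\times\cx$ on $V$. We require that the band be $\{x\ge0\}$ and that its positive side be $\operatorname{Im}x>0$. Choose a fiber coordinate $y$ on $\eta$ in which $\sigma=x$. Define an immersion near $Q$ by
$$(\theta,x,y)\mapsto(e^{id\theta},\ x+y,\ x-y).$$
Choose the sign of $d$ so that orientation is preserved. Compared with our framings, the differential along the circle is a loop in $GL^+_5(\re)$, whose class depends on the parity of $d$. For one of the values $|d|=1,2$ the loop is trivial. With this choice we may assume that the bundle isomorphism is the differential near $Q$.

In this model, $V$ maps into $\Sigma$. Since $|z|^2-|w|^2=4\operatorname{Re}(\bar xy)$, the section $\sigma$ maps to the positive normal direction of $W$. The function $\arg x$ extends to a map $V-Q\to S^1$ dual to the bands. Hence the model extends to a map $V\to\Sigma\subset W$ under which only $Q$ goes to $O$.

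We have $\dim V=3$ and $\pi_k(S^4)=0$ for $k\le3$. So the bundle isomorphism can be deformed, away from $Q$, until it takes $\sigma$ to the normal of $W$ and $TV\oplus\sigma^\perp$ to $TW$. Apply Theorem~\ref{hirsch} to $V-Q\to W-O$. We obtain an immersion of $V$ in $W$, and an identification of $\eta$ with its normal bundle in $S^5$. This defines $f$ near $V$, satisfying (2).

Extend the coordinates $(z,w)$ of $f$ to a map $N\to\cx^2$ whose zero set is $Q\cup\Lambda$, where $\Lambda\subset N-V$ is a link of transverse zeros. Near each component of $\Lambda$ put $u=e^{id\theta}$, choosing $d$ as before. Then extend $u$ arbitrarily. We get a map $g\colon N\to S^5$ with $g^{-1}(O)=Q\cup\Lambda$. We may assume that $g^{-1}(\infty)$ is finite, and that the bundle isomorphism is $dg$ near $V\cup\Lambda$.

Choose a ball $D\subset N-(V\cup\Lambda)$ whose interior contains $g^{-1}(\infty)$ and the point where $T^V$ was not trivialized. The complement of $V\cup\Lambda\cup D$ is connected. So Theorem~\ref{hirsch}, with target $S^5-O$, extends $f$ to the complement of a slightly smaller ball. This gives (1).

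The sphere $f|\bd D$ is null-homotopic in $S^5-O$, because $g(D)$ misses $O$. The manifold $S^5-O$ is parallelizable, so the regular homotopy class of the sphere is determined by an element of $\pi_4(SO(5))=\z_2$. A small round sphere with its two coorientations gives two classes. They differ by the clutching map of $TS^5$, which is nontrivial. This proves (3).
\end{proof}

\begin{theorem}
\label{main}
Every closed connected orientable smooth 5-manifold is PL homeomorphic to $\hy^5/G$ for a finite-index, orientation-preserving subgroup $G$ of $\Gamma$.
\end{theorem}

\begin{proof}
Take the map $f$ of Proposition~\ref{immerse}, and make it PL. We will extend it over a ball, with branching only along hypersurfaces in shells.

Cut the regular homotopy into small steps. This gives finitely many PL immersed collars $\Theta_j=S^4\times\re$ in $S^5-O$, with compact closures, and cooriented spheres $S_0,\dots,S_n$. Here $S_0=f|\bd D$ and $S_n$ is a standard embedded sphere. Writing $t$ for the collar coordinate, both $S_{j-1}$ and $S_j$ lie in the part $|t|<1$ of $\Theta_j$ and are isotopic to levels. The manifold already constructed is always to lie on the lower side of its boundary.

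Choose $r$ so small that the collars miss $\{\rho\le4r\}$ and $V$ is $r$-standard. Choose a fine triangulation of $S^5$ such that, in each collar, $t$ is linear on the lifted simplices over $|t|\le3$. Let $K$ be the subdivision provided by Proposition~\ref{base}.

The boundary can always be moved \emph{forward}, by attaching the part of $\Theta_j$ between it and a higher parallel hypersurface. This introduces no branching. We now show how to move it backward.

Order the lifted vertices of $K$ by the value of $t$, breaking ties arbitrarily. We may assume that $t\ne\pm2$ at the vertices. Let $v_1<\dots<v_l$ be those with $|t|<2$. Choose numbers $c<c_1<\dots<c_l<1/8$ and put
$$N_k^-=\bigcup_{v<v_k}\{x_v\ge c_k\},\qquad N_k^+=N_k^-\cup B_{v_k}.$$
Both $N_k^-$ and $N_{k-1}^+$ are regular neighborhoods of the full subcomplex on the vertices below $v_k$. The first lies in the interior of the second, so there is a forward move from $\bd N_k^-$ to $\bd N_{k-1}^+$. The sets $N_l^+$ and $N_1^-$ are isotopic to sublevel sets of $t$. Hence there are also forward moves from $S_{j-1}$ to $\bd N_l^+$, and from $\bd N_1^-$ to $S_j$. It remains to pass from $\bd N_k^+$ to $\bd N_k^-$.

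The closure $L_k$ of $N_k^+-N_k^-$ is a regular neighborhood of $v_k$. It is thus a ball, and it embeds in $S^5$. The set $E_k=L_k\cap\bd N_k^+$ lies in the shell of $v_k$. Identify the shell with the link of $v_k$. Then $E_k$ is a regular neighborhood of the full subcomplex of the link on the vertices above $v_k$.

This subcomplex is contractible. Indeed, $t$ is a product projection, so the part of the link where $t>t(v_k)$ is the interior of a ball. Add to it the full subcomplex on the later vertices with $t=t(v_k)$. This lies in the boundary of the ball, so the union is still contractible. The union deformation retracts onto our subcomplex, by shrinking the coordinates of the earlier vertices.

Attach the ball $S^5-\operatorname{int}L_k$ along $E_k$, and map it to $S^5$ by inclusion. The new boundary is $\bd N_k^-$. After the next forward move, the map is an orientation-preserving local homeomorphism at all the new interior points, except along $Y_k=\bd E_k$. Around $Y_k$, the old manifold, the attached ball and the forward collar together make two full turns. So the map is a standard double branched cover along $Y_k$, which is a locally flat hypersurface in a shell. The forward collars make the different $Y_k$ disjoint in the domain.

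Do this for $k=l,\dots,1$ in each collar, until the boundary is $S_n$. Then cap off with the ball that $S_n$ bounds on its upper side in $S^5$.

Every piece before the cap is either a collar or a ball attached along a contractible set. These pieces therefore form an $h$-cobordism from $S_0$ to $S_n$. With the cap they form a contractible PL 5-manifold bounded by $S^4$. By the PL Poincar\'e theorem in dimension 5, this manifold is a ball. We have thus obtained a PL branched cover $N\to S^5$. It has branching index 2 along the disjoint submanifolds $V$ and $Y_k$, and no other branching.

Near each of these submanifolds, the cover is a standard double cover followed by an immersion. We may therefore move each one by an isotopy of the intermediate neighborhood, independently of the others. By Proposition~\ref{base}, we can move them all into the singular set of some $\hy^5/G\cong S^5$ with $G<\Gamma$. The rotations of $\Gamma$ have even order, so Proposition~\ref{lift} completes the proof.
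\end{proof}

\begin{example}
By Selberg's lemma, $G$ has a torsion-free normal subgroup of finite index. So every closed orientable smooth 5-manifold is the quotient of a closed hyperbolic 5-manifold by a finite group of isometries. These hyperbolic manifolds are all commensurable with Makarov's prism, and all point stabilizers are 2-groups. The theorem applies, for instance, to the Wu manifold $SU(3)/SO(3)$ and to all 5-dimensional lens spaces. Since it preserves the PL type, it also realizes each of the fake 5-tori.
\end{example}

\begin{remark}
Orientability is used in \S\ref{covers}, and we make no claim about nonorientable manifolds. The geometric part of the proof depends on the slab $\Pi$, and we do not know a substitute for it in dimensions above 5. The singular sets constructed here are branched polyhedra, so the argument does not decide whether $S^5$ contains a link with complete hyperbolic complement.
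\end{remark}

\begin{thebibliography}{99}
\bibitem{Gromov} M. Gromov, \emph{Manifolds: where do we come from? What are we? Where are we going?}, in: The Poincar\'e Conjecture, Clay Math. Proc. 19, 2014.
\end{thebibliography}

\end{document}
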